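# Subsumption of Constrained Refinement Types Is Decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Refinement types annotate data with patterns, which are ordered by non-structural subtyping. When annotations are inferred, the result is a constrained type that must be compared with a signature. The decidability of this subsumption problem was left open by Trifonov and Smith in 1996. We prove that it is decidable for one constructor of any arity and variance together with any finite set of constants, over finite, regular and arbitrary trees. More generally, we decide satisfiability of Boolean combinations of existentially quantified constraints, and hence the existential theory of the subtype order. We also show that a single quantifier alternation makes the theory undecidable.

## 1 Introduction

A refinement type records what is known about the values of a term [FP91]. Roux [Rou11] uses such types to prove termination of higher-order rewriting. His type $\mathbf B(p)$ contains the binary trees described by a pattern $p$, built from variables, $\mathrm{leaf}$, $\mathrm{node}$, a wildcard and an empty pattern. Dependency pairs are then read off the patterns. Every pattern has to be written by hand, and Roux proposes that a compiler should infer them, so that proving termination becomes a task for type inference.

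In the presence of subtyping, inference produces a *constrained type* $\forall\vec\alpha[C].T$, where $C$ is a set of inequalities between patterns. Two questions follow. Is the inferred type at least as general as the signature declared by the user? Can it be replaced by a smaller type with the same meaning? Both come down to *subsumption*, that is, to the truth of a sentence

$$\forall\vec\beta.\ \bigl(C\Rightarrow\exists\vec\alpha.\,D\bigr)$$

in which $C$ and $D$ are sets of inequalities.

The wildcard and the empty pattern are comparable with trees of every shape. The order on patterns is therefore the *non-structural* subtype order, for which such questions are notoriously difficult. Trifonov and Smith [TS96] posed the subsumption problem for this order and gave a decidable approximation. Su et al. [SAN+02] later showed that the full first-order theory is undecidable.

In this article we show that subsumption is decidable. We do so for every signature with one non-constant constructor, which covers both Roux's patterns and the function types of Trifonov and Smith. The same procedure decides the existential theory. This is the last decidable level of the quantifier hierarchy, since the $\exists^*\forall^*$ theory of Roux's patterns is undecidable.

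The proof has two parts. We first show that a counterexample is described by a bounded number of paths in trees. These paths constrain each other whenever the end of one reappears inside another. This is not a regular condition, and repetitions can be nested arbitrarily deeply. We then remove one level of repetition at a time, by a change of alphabet. The main difficulty is to keep the alphabets bounded. We achieve this by a construction that breaks long repetitions of one path without disturbing the others.

We define the order in Section 2, state the results in Section 3, and conclude with a comparison with earlier work.

## 2 Syntax and Subtyping Rules

A *signature* consists of the labels $\bot$ and $\top$, finitely many constants, and one constructor $c$ of arity $d\ge1$. Each argument position of $c$ is declared covariant or contravariant. Labels are ordered by $\bot\le\ell\le\top$, and distinct labels are otherwise incomparable. *Patterns* and *types* are given by

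$$p,q::=\alpha\mid\bot\mid\top\mid\kappa\mid c(p_1,\dots,p_d)\qquad\qquad T,U::=\mathbf B(p)\mid T\to U$$

where $\alpha$ ranges over variables and $\kappa$ over constants.

Roux's patterns have the constant $\mathrm{leaf}$ and the binary covariant constructor $\mathrm{node}$, with $\top$ as the wildcard. The types of [TS96] are the patterns obtained by taking the function arrow for $c$.

A *tree* is a finite or infinite closed pattern. It is *regular* if it has finitely many distinct subtrees. A *path* is a word over $\{1,\dots,d\}$. It is *even* or *odd* according to the number of contravariant positions in it. We write $G(\pi)$ for the label of the tree $G$ at the path $\pi$, and $G|\pi$ for the subtree there.

**Definition 1.** For trees $G,H$ we write $G\le H$ if, for every path $\pi$ present in both, $G(\pi)\le H(\pi)$ when $\pi$ is even and $H(\pi)\le G(\pi)$ when $\pi$ is odd. The order is carried to types by the rules:

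- $\mathbf B(p)\le\mathbf B(q)$ if $p\le q$;
- $T_1\to U_1\le T_2\to U_2$ if $T_2\le T_1$ and $U_1\le U_2$.

**Definition 2.** A *constraint* is a finite conjunction of inequalities between patterns. An *existential constraint* is a formula $\exists\vec\alpha.\,D$, where $D$ is a constraint. A *constrained type* is an expression $\forall\vec\alpha[C].T$, where $\vec\alpha$ lists the variables of the constraint $C$ and the type $T$.

An inequality between two types either is false, because their shapes differ, or unfolds into a constraint.

## 3 Semantics and the Main Theorem

Variables are interpreted in one of three *domains*: the finite trees, the regular trees, or all trees.

**Definition 3.** An *instance* of $\forall\vec\alpha[C].T$ is a closed type above $T\theta$ for some solution $\theta$ of $C$. One constrained type *subsumes* another if it has all the instances of the other.

**Theorem 4.** *For every signature and each of the three domains, satisfiability of Boolean combinations of existential constraints is decidable.*

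**Corollary 5.** *For every signature and each of the three domains:*

1. *subsumption of constrained types is decidable;*
2. *the existential theory of the subtype order is decidable;*
3. *given a constrained type, one can compute a smallest constrained type with the same instances.*

**Proof.** The type $\forall\vec\alpha[C_1].T_1$ fails to subsume $\forall\vec\beta[C_2].T_2$ exactly when
$$C_2\wedge\neg\exists\vec\alpha.\,(C_1\wedge T_1\le T_2)$$
is satisfiable. Every quantifier-free formula is a Boolean combination of constraints. For the last item, enumerate the constrained types by size, up to renaming, and test subsumption in both directions. ∎

The theorem cannot be extended to arbitrary formulas under the inner quantifier.

**Theorem 6.** *For the binary covariant constructor, with or without constants, the $\exists^*\forall^*$ theory of the subtype order is undecidable in each of the three domains.*

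Both theorems are proved in the appendices. We illustrate the first with two examples.

**Example 1.** Let $\mathrm{twice}$ have the type $\forall\gamma.(\mathbf B(\gamma)\to\mathbf B(\gamma))\to\mathbf B(\gamma)\to\mathbf B(\gamma)$. With its pattern arguments left implicit, the term $\lambda x.\,\mathrm{twice}\ (\lambda y.\,\mathrm{Node}\ y\ \mathrm{Leaf})\ x$ receives the type
$$\forall\alpha\gamma[\alpha\le\gamma,\ \mathrm{node}(\gamma,\mathrm{leaf})\le\gamma].\ \mathbf B(\alpha)\to\mathbf B(\gamma).$$
Put $p=\mathrm{node}(\mathrm{node}(\top,\mathrm{leaf}),\mathrm{leaf})$, and suppose the user declares
$$\forall\beta[\beta\le\mathrm{node}(\beta,\mathrm{leaf})].\ \mathbf B(\beta)\to\mathbf B(p).$$
The inferred type subsumes the declaration: take $\alpha=\beta$ and $\gamma=p$, and use the hypothesis on $\beta$ twice. The existential quantifier accounts for this choice of $\alpha$ and $\gamma$.

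**Example 2.** The constraint $\alpha\le\mathrm{node}(\alpha,\bot)\wedge\beta\le\mathrm{node}(\beta,\bot)$ says that $\alpha$ and $\beta$ are left combs. It is compatible with $\alpha\not\le\beta$, witnessed by a path $1^i$ at which $\alpha$ has a node and $\beta$ has $\bot$. It is likewise compatible with $\beta\not\le\alpha$, witnessed by a path $1^j$. It is not compatible with both, because one of the two paths is a prefix of the other. Negated constraints therefore cannot be treated one at a time.

## 4 Comparison, future work

Satisfiability of a single constraint is decided by a closure computation [PWO97, TS96], and Lemma 7 below is a version of that standard result. Pottier [Pot96] introduced entailment as a tool for simplifying constraints.

Plain entailment is the special case of subsumption without existential quantifier, and is Problem 16 of the TLCA list [TLCA]. Henglein and Rehof [HR98] proved it PSPACE-hard, and our problems inherit this bound. Niehren and Priesnitz [NP03] characterized it by automata and word equations. Their observation that the difficulty lies in comparing suffixes of a path is the starting point of our reduction. Plain entailment involves a single path. Our subject is the interaction of several paths, which already arises for one existential constraint.

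Su et al. [SAN+02] proved that the first-order theory is undecidable in the presence of a binary constructor, and decidable for unary constructors. Theorem 6 is a version of their negative result with one alternation, and has a different proof.

Other decidability results change the order. Kuncak and Rinard [KR03] decide the first-order theory of structural subtyping on finite types, where comparable trees have the same shape. Dolan [Dol17] obtains decidable subsumption by constructing the lattice of types differently. Corollary 5 concerns the ordinary lattice of trees.

Several tools in the proof are classical:

- the failure function of string matching [KMP77];
- the passage to return words and derived sequences [Dur98];
- the principle that structures of bounded tree-depth have bounded cores [NO06], which underlies Lemma 13;
- the interval halving of Ehrenfeucht–Fraïssé games, used in Lemma 16.

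The new ingredient is the depth bound of Theorem 12.

Three limitations remain. First, the bound on running time that our proof gives is not elementary, and we do not determine the exact complexity. Second, with two distinct non-constant constructors, paths can also clash in their interiors, which our argument does not cover. Third, our variables range over single patterns, whereas the normalization proof of [Rou11] interprets them by sets of patterns. Using constrained signatures inside that termination criterion would need a separate soundness proof.

## A Proof of Theorem 4

We first replace each negated existential constraint by bounds of a simple shape. We then translate the resulting question into a problem on words, and solve that problem.

### A.1 Bounds and probes

Fix a constraint $C$. Its *terms* are its subpatterns, together with any further variables under consideration. Let $\preceq$ be the least preorder on terms that contains $C$ and is closed under decomposition: $c(\vec p)\preceq c(\vec q)$ implies $p_i\preceq q_i$ for covariant $i$, and $q_i\preceq p_i$ for contravariant $i$.

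The *path automaton* of $C$ has states $(p,+)$ and $(p,-)$, where $p$ is a term. On the letter $i$, it moves from $(p,+)$ to $q_i$ whenever $p\preceq c(\vec q)$, and from $(p,-)$ to $q_i$ whenever $c(\vec q)\preceq p$. The sign is kept if $i$ is covariant and reversed otherwise.

A *bound* is a triple $(p,+,G)$, meaning $G\le p$, or $(p,-,G)$, meaning $p\le G$, where $G$ is a tree. If a path $\pi$ of $G$ leads from $(p,\epsilon)$ to $(p',\epsilon')$, the bound $(p',\epsilon',G|\pi)$ is *derived* from $(p,\epsilon,G)$.

**Lemma 7.** *The constraint $C$, together with finitely many bounds, has a solution in arbitrary trees if and only if:*

- *(S0) $\mathrm{root}(p)\le\mathrm{root}(q)$ for all non-variable terms $p\preceq q$;*
- *(S1) $\mathrm{root}(G)\le\mathrm{root}(q)$ whenever $(p,+,G)$ is derived and $p\preceq q$ with $q$ non-variable, and dually for the sign $-$;*
- *(S2) $G\le H$ whenever $(p,+,G)$ and $(q,-,H)$ are derived and $p\preceq q$.*

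*The solution can be chosen regular if the bounds are regular. It can be chosen finite if the bounds are finite and $C$ alone has a finite solution.*

**Proof.** The conditions are clearly necessary. Suppose they hold, and call terms and trees *items*. Define $\sqsubseteq$ to be $\preceq$ between terms and $\le$ between trees. Put $G\sqsubseteq q$ if $(p,+,G)$ is derived for some $p\preceq q$, and define $q\sqsubseteq G$ dually. This relation is transitive through terms, orders the roots of non-variable items, and is closed under decomposition.

For a set $A$ of items, let $A{\downarrow}$ consist of the trees in $A$ and the non-variable items $\sqsubseteq$-below a term of $A$. Define $B{\uparrow}$ dually. If every item of $A$ is below every item of $B$, the same holds for $A{\downarrow}$ and $B{\uparrow}$. In that case define a tree $[A,B]$ as follows.

- If all items of $A{\downarrow}$ are $\bot$, it is $\bot$.
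- Otherwise, if all items of $B{\uparrow}$ are $\top$, it is $\top$.
- Otherwise the remaining items of both sets have a common root, which is the root of $[A,B]$. If it is $c$, let $A_i$ and $B_i$ collect the $i$-th children of the items of $A{\downarrow}$ and $B{\uparrow}$. The $i$-th child is $[A_i,B_i]$ for covariant $i$, and $[B_i,A_i]$ for contravariant $i$.

Induction on paths gives two facts. First, $[A,B]\le[A',B']$ if $A{\downarrow}\subseteq A'{\downarrow}$ and $B'{\uparrow}\subseteq B{\uparrow}$. Second, $[A,B]$ lies above the trees in $A{\downarrow}$ and below those in $B{\uparrow}$.

Put $\theta\alpha=[\{\alpha\},\{\alpha\}]$. By closure under decomposition, $p\theta=[\{p\},\{p\}]$ for every term $p$. The two facts then show that $\theta$ is a solution. It is regular if only finitely many items are involved.

Suppose finally that the bounds have height at most $h$, and follow a path $\pi$ in $\theta\alpha$. If one of the two sets reached contains no term, the branch ends within $h+1$ further steps. If both contain terms, the path automaton can read $\pi$ from both $(\alpha,+)$ and $(\alpha,-)$. Then $\pi$ is present in the value of $\alpha$ under every solution of $C$. So $\theta$ is finite if some solution of $C$ is. ∎

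In the absence of bounds the construction is effective, so solvability of a single constraint is decidable in each domain.

Among the trees with label $\ell$ at the path $w$ there is a least one, $L(w,\ell)$, and a greatest one, $U(w,\ell)$. Both are obtained by filling all remaining argument positions with $\bot$ or $\top$, according to parity. A *probe* is a bound of the form $(\alpha,+,L(w,\ell))$ or $(\alpha,-,U(w,\ell))$. We call $(\alpha,\pm)$ its start, $w$ its path and $\ell$ its label.

**Definition 8.** A *refutation* of $\exists\vec\beta.\,D$ is a set of probes on its free variables, of one of the following two kinds. Here $\preceq$ and the path automaton are those of $D$.

- (R1) One probe, whose path leads from its start to $(p,+)$, and whose label is not below $\mathrm{root}(q)$ for some non-variable $q\succeq p$; or the dual situation.
- (R2) Two probes, with paths $\pi v,\pi'v$ and labels $\ell,\ell'$. The paths $\pi,\pi'$ lead from the respective starts to states $(p,+),(q,-)$ with $p\preceq q$. Moreover $\ell\not\le\ell'$ if $v$ is even, and $\ell'\not\le\ell$ if $v$ is odd.

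**Lemma 9.** *Suppose $D$ has a solution in the chosen domain. A valuation $\theta$ in that domain falsifies $\exists\vec\beta.\,D$ if and only if it satisfies some refutation.*

**Proof.** A refutation violates (S1) or (S2) for $D$, so it is incompatible with $D$.

Conversely, apply Lemma 7 to $D$ and the bounds $\theta\alpha\le\alpha\le\theta\alpha$, for all free variables $\alpha$. If $\theta$ falsifies the formula, then (S1) or (S2) fails. A failure of (S1) exhibits a path and a label of some $\theta\alpha$ as in (R1). A failure of (S2) gives $\theta\alpha|\pi\not\le\theta\alpha'|\pi'$, and a path $v$ witnessing this gives (R2). ∎

### A.2 A problem on words

For a word $t$, we write $t(i)$ for its $i$-th letter and $t[i,j]$ for $t(i+1)\cdots t(j)$. An occurrence of a factor at $t[i,j]$ has *offset* $i$.

**Definition 10.** A *system* on $k$ words consists of:

- a finite set $Q$ of states, with *start states* $s_1,\dots,s_k$ and distinct *end states* $e_1,\dots,e_k$;
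- an alphabet, with a partial map $\delta_\sigma:Q\rightharpoonup Q$ for each letter $\sigma$;
- a finite set $\Omega$ of *signals*, containing a signal $\mathsf{bad}$, and subsets $S^-,S^+\subseteq\Omega$;
- a set $\lambda(\sigma,q;\tau,r)\subseteq\Omega$ for all letters $\sigma,\tau$ and states $q,r$.

No end state is in the image of any $\delta_\sigma$. A letter whose map is defined at an end state is defined nowhere else, and is called an *end letter*. We put $\delta_{tt'}=\delta_t\circ\delta_{t'}$, so states are computed from right to left.

Let $x_1,\dots,x_k$ be words with $\delta_{x_a}(e_a)=s_a$. Let $q_a(j)=\delta_{x_a[j,|x_a|]}(e_a)$ be the state after the $j$-th letter of $x_a$. An *alignment* is a pair of letter positions $(a,j)$, $(b,i)$ such that $x_a[0,j-1]$ is a suffix of $x_b[0,i-1]$. This common word is its *matched part*, and its *shift* is $i-j$. It *emits* the signals
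$$\lambda\bigl(x_a(j),q_a(j);\,x_b(i),q_b(i)\bigr).$$

The words form a *solution* if no alignment of positive shift emits $\mathsf{bad}$, and the set of all signals emitted at shift $0$ lies between $S^-$ and $S^+$.

Note that the last letter of $x_a$ occurs nowhere else in a solution.

**Theorem 11.** *It is decidable whether a system over a finite alphabet has a solution.*

Before proving this, we derive the main theorem from it.

**Proof of Theorem 4.** Pass to disjunctive normal form, and drop the positive existential quantifiers after renaming their variables. We are left with formulas
$$C\wedge\bigwedge_l\neg\exists\vec\beta.\,D_l.$$
We may assume that $C$ and every $D_l$ are solvable in the domain. By Lemmas 7 and 9, the formula is satisfiable if and only if one can choose a refutation for each $l$ so that all the chosen probes together satisfy (S1) and (S2) for $C$.

There are finitely many choices for the kinds of the refutations and for the starts and labels of their probes. Fix one, and let $w_1,\dots,w_k$ be the unknown paths.

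For each probe $a$, build a deterministic automaton reading $w_a$. Its state records the parity, the sets of states reached in the path automata of $C$ and of the relevant $D_l$, and whether (S1) has failed at a proper prefix. Conditions (S1) and (R1) depend only on the state $s_a$ reached at the end. We enumerate the admissible values of $s_1,\dots,s_k$.

Condition (S2) concerns pairs of factorizations $w_a=\pi v$ and $w_b=\pi'v'$. For certain pairs of states reached after $\pi$ and $\pi'$, it requires $L(v,\ell)\le U(v',\ell')$. There are three cases.

- If neither of $v,v'$ is a prefix of the other, the inequality holds.
- If $v=v'$, it compares $\ell$ with $\ell'$, in the direction given by the parity of $v$.
- If one is a proper prefix of the other, it compares the label at the end of the shorter path with $c$, in the direction given by the parity of that path.

Condition (R2) asks for a pair of factorizations with $v=v'$, subject to conditions on the states and the parity of $v$. In all cases the parity of $v$ is determined by $s_a$ and the state after $\pi$.

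Let $Q$ be the disjoint union of the $k$ automata and $k$ end states. The letters $1,\dots,d$ act by the transition functions. A new letter $\#_a$ sends $e_a$ to the initial state of the $a$-th automaton. Let $x_a$ be the reversal of $w_a$ followed by $\#_a$.

Alignments are now exactly the pairs of factorizations in which $v$ is a prefix of $v'$. The shift is $0$ exactly when $v=v'$. If the alignment has letters and states $(\sigma,q;\tau,r)$, the states after $\pi$ and $\pi'$ are $\delta_\sigma(q)$ and $\delta_\tau(r)$. Let $\lambda$ emit:

- $\mathsf{bad}$, if these states violate (S2) when $v$ is a proper prefix of $v'$;
- $\mathsf{bad}_0$, if they violate (S2) when $v=v'$;
- $\mathsf{ok}_l$, if they witness (R2) for $D_l$ when $v=v'$.

Take $S^+=\Omega\setminus\{\mathsf{bad}_0\}$, and let $S^-$ contain $\mathsf{ok}_l$ for each refutation of kind (R2). The solutions of this system are exactly the required choices of paths. ∎

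### A.3 Keeping the alphabet small

Given a solution, call the prefixes of $x_1,\dots,x_k$ its *nodes*. For a nonempty word $t$, let $f(t)$ be the longest proper suffix of $t$ that is a node. Appending a letter increases $|f(t)|$ by at most one.

For a node $p$, let $\mathrm{Next}(p)$ be the set of letters $\sigma$ such that $p'\sigma$ is a node for some suffix $p'$ of $p$, possibly $p$ itself. The *depth* of the solution is the largest size of such a set.

Let $K_a$ be the length of the longest prefix of $x_a$ that occurs at a positive offset in some $x_b$, or $0$ if there is none. The *weight* of the solution is the list of the $K_a$ in increasing order, followed by $\sum_a|x_a|$. Weights are well-ordered lexicographically.

**Theorem 12.** *The depth of a solution of least weight is bounded by a computable function of $k$, $|Q|$ and $|\Omega|$.*

The bound does not depend on the alphabet. We prove it in A.4, and first show how it is used.

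**Lemma 13.** *A solution of depth at most $D$ can be replaced by one of the same weight whose number of distinct letters is bounded by a computable function of $D$, $|Q|$ and $|\Omega|$.*

**Proof.** Consider tuples of at most $D$ distinct letters. The *table* of a tuple lists the maps $\delta$ of its entries and the values of $\lambda$ on them. The *class* of a tuple of length $D$ is its table. The class of a shorter tuple is its table together with the set of classes of its extensions by one letter. The number of classes is computably bounded.

Starting from the empty tuple, choose for each chosen tuple one extension of each available class. The chosen tuples involve a bounded number of letters.

For each node $p$, list $\mathrm{Next}(p)$ as a tuple $T(p)$, which extends $T(f(p))$ when $p$ is nonempty. By induction on $|p|$, pick a chosen tuple $T'(p)$ of the same class, which likewise extends $T'(f(p))$. Now replace each letter $\sigma$ that follows a prefix $p$ by the entry of $T'(p)$ at the position of $\sigma$ in $T(p)$.

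If a node $p'$ is a suffix of $p$, then $T(p')$ and $T'(p')$ are initial segments of $T(p)$ and $T'(p)$. The two letters of an alignment therefore keep their table, and they are equal after the replacement exactly when they were equal before. By induction on the length of the matched part, the alignments are unchanged. So are the states, the signals and the weight. ∎

**Proof of Theorem 11.** Call a system *trivial* if $s_a=e_a$ for all $a$. All its words must be empty, so it is solvable exactly when $S^-=\emptyset$.

*Derivatives.* An *opening* of a nontrivial system chooses, for each $a$ with $s_a\ne e_a$, a letter $\sigma_a$ and a state $r_a$ with $\delta_{\sigma_a}(r_a)=s_a$. We require that
$$S=\bigcup_{a,b}\lambda(\sigma_a,r_a;\sigma_b,r_b)\subseteq S^+.$$
Call the $\sigma_a$ and all end letters *cuts*. The *derivative* for this opening is the following system.

- Its states are the $e_a$ and the pairs $(\sigma,q)$, where $\sigma$ is a cut that is not an end letter and $q\in\mathrm{dom}\,\delta_\sigma$. For an end letter $\sigma$ we identify $(\sigma,e_a)$ with $e_a$. The start states are $(\sigma_a,r_a)$, or $e_a$ if $s_a=e_a$.
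- Its letters are the words $\sigma t\tau$, where $\sigma,\tau$ are cuts, $\sigma$ is not an end letter, and $t$ contains no cut. We call $t\tau$ the *body*.
- This letter maps $(\tau,q)$ to $(\sigma,\delta_{t\tau}(q))$, under two provisos. The value $\delta_{\sigma t\tau}(q)$ must be defined. Also, no letter $\sigma'$ of the body, with its state $q'$, may have $\mathsf{bad}\in\lambda(\sigma_a,r_a;\sigma',q')$ for any $a$.
- Two letters with different initial cuts emit nothing. Otherwise they emit the signals obtained by comparing their bodies position by position, up to and including the first difference.
- $S^-$ is replaced by $S^-\setminus S$.

Split each word of a solution at its cuts, so that consecutive pieces share a cut. Old alignments with empty matched part are accounted for by $S$ and by the second proviso. Every other old alignment begins at a cut on both sides. Since no body is a proper prefix of another, these are exactly the comparisons made by the new alignments, and shift $0$ corresponds to shift $0$.

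Thus the solutions with a given opening correspond exactly to the solutions of the derivative. The passage does not increase any $K_a$ and decreases the total length, so it decreases the weight.

*The algorithm.* Let the input system have $n$ states. The property that every $\mathrm{dom}\,\delta_\sigma$ has at most $n$ elements passes to derivatives. Hence all iterated derivatives have at most $k(n+1)$ states.

By Theorem 12 and Lemma 13, we can compute a number $B$ with the following property: every solvable system with at most $k(n+1)$ states and signals $\Omega$ has a least-weight solution using at most $B$ letters. Take $B$ at least as large as the input alphabet.

Call a system *small* if it has signals $\Omega$, at most $k(n+1)$ states, domains of size at most $n$, and at most $B$ letters. Up to renaming there are finitely many. Draw an edge from one small system to another if the second is a derivative of the first, restricted to some of its letters.

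The edges are computable. We must find at most $B$ distinct words with prescribed maps and prescribed pairwise signals. A finite automaton that reads these words in parallel, guessing their states, checks all these conditions, so this is an emptiness test.

We claim that a small system is solvable if and only if it reaches a solvable trivial system. Solutions lift backwards along edges, which gives one direction. Conversely, take a least-weight solution of a nontrivial small system. The corresponding derivative has a solution of smaller weight, and hence has such a solution over at most $B$ letters. This gives an edge to a small system whose least weight is smaller. The claim follows by induction on the weight. ∎

### A.4 The depth bound

Fix a solution of least weight. Throughout, "bounded" means bounded by a computable function of $k$, $|Q|$ and $|\Omega|$.

Large depth will give two continuations of a prefix that the system cannot distinguish. We use one to divert the repetitions of the other, which lowers the weight.

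The *rank* of a word $t$ is the size of the image of $\delta_t$. The rank of a word is at most that of any of its factors, and nodes have positive rank.

A state $q\in\mathrm{dom}\,\delta_t$ placed after $t$ determines a state after each letter of $t$. We define two further invariants.

- $\mathrm{Ok}(t)$ is the set of such $q$ for which no alignment of a position of the solution with a position of $t$ emits $\mathsf{bad}$. Here $t$ takes the place of $x_b$ in Definition 10, and shift $0$ is included.
- $\mathrm{Diag}(t)(q,r)$ is the set of signals emitted by comparing $t$ with itself letter by letter, the two copies ending in $q$ and $r$.

The state after an occurrence of $t$ at a positive offset in the solution belongs to $\mathrm{Ok}(t)$. We also have
$$\mathrm{Ok}(tt')\subseteq\mathrm{Ok}(t'),\qquad\delta_{t'}(\mathrm{Ok}(tt'))\subseteq\mathrm{Ok}(t).$$

**Definition 14.** A *ladder* with threshold $m\ge0$ is a sequence of *rungs* $(P_i,y_i)$, where $y_i$ is nonempty and all the words $u_i=P_iy_i$ are prefixes of a single $x_b$. We require:

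- (L1) $|P_1|>2m$, the word $u_i$ is a prefix of $P_{i+1}$, and $P_i$ is a suffix of $P_{i+1}$;
- (L2) all the $f(u_i)$ are the same node, of length $m$;
- (L3) $|f(P_iy)|\le m$ for every prefix $y$ of $y_i$ with $|y|>m$.

The *type* of a rung is $(\delta_{y_i},\mathrm{Ok}(u_i^-),\mathrm{Diag}(u_i))$, where $u_i^-$ is $u_i$ without its first letter.

A *twin ladder* is a ladder with three rungs, such that the first and third have the same type and no $K_a$ lies in $[\,|u_1|,|u_3|\,]$. Its *rank* is the rank $\rho$ of $P_2$. Its *window* $W$ is $P_1$ without its first $2m$ letters. Its *span* is the largest number of disjoint factors of $W$ of rank $\rho$.

Subsequences of ladders are ladders. We record three observations.

**(O1)** *There is a bounded number $d_0$ such that every ladder with $d_0$ rungs contains a twin ladder.* If there are $T$ types, take $k+1$ consecutive groups of $2T+1$ rungs. One group avoids all the $K_a$, and it contains three rungs of the same type.

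**(O2)** *The final occurrence of $P_i$ in $P_{i+1}$ has offset at least $|u_i|-m$.* Otherwise it would give a node longer than $m$ that is a proper suffix of $u_i$.

**(O3)** *After its first $2m$ letters, $P_{i+j}$ contains at least $2^{j-1}-1$ disjoint occurrences of $P_i$.* By (O2) and induction, it contains $2^j$ occurrences whose offsets differ by more than $|P_i|-m$. This number exceeds both $m$ and $|P_i|/2$. Discard the first two occurrences, and every second one of the rest.

Given a twin ladder, (O2) allows us to write
$$P_2=uW,\qquad u=u_1g.$$
We put
$$Y=Wy_3g,\qquad N=Y^{|Q|!}.$$
The word $N$ is the one we shall insert after occurrences of $u$.

**Lemma 15.** *For a twin ladder of rank $\rho$ and positive span:*

1. *Two distinct occurrences of $u$ in a word are more than $|W|+m$ letters apart.*
2. *The word $uWy_3$ is not a node, $u$ occurs in $uN$ only as a prefix, and the longest node that is a suffix of $uN$ is $f(u)$. Any node with an occurrence in $uN$ ending inside $N$ occurs at a positive offset in $x_b$.*
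3. *$\mathrm{Ok}(u)\subseteq\mathrm{Ok}(uN)$, and $\mathrm{Diag}(uN)(q,r)\subseteq\mathrm{Diag}(u)(q,r)$ for $q,r\in\mathrm{Ok}(u)$.*
4. *If $W[0,v]$ has rank $\rho$, then $\delta_N$ fixes every state in the image of $\delta_{W[0,v]}$.*

**Proof.** (1) Suppose the offsets differ by $h\le|W|+m=|P_1|-m$. Then $u_1$ without its first $h$ letters is a node longer than $m$, contrary to (L2).

(2) The word $uWy_3=P_2y_3$ is a proper suffix of $u_3$ and is longer than $m$. So it is not a node, and the longest node among its suffixes is $f(u_3)=f(u_1)$. Consequently, for every prefix $g'$ of $g$:

$(*)$ the nodes that are suffixes of $P_2y_3g'$ are exactly the nodes that are proper suffixes of $u_1g'$.

These nodes are shorter than $u$, and for $g'=g$ the longest is $f(u)$. An occurrence of $u$ ending within the first $|W|+m$ letters of $Y$ is excluded by (1). One ending later in $y_3$ is excluded by (L3).

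For each subsequent copy of $Y$, induction shows that the occurrences of nodes ending in it lie within $f(u)Y$. This is a proper suffix of $uY$, so the same conclusions hold. The last assertion follows from $(*)$ and from the occurrence of $P_2y_3$ as a proper suffix of $u_3$.

(3) If $q\in\mathrm{Ok}(u)$, then
$$\delta_g(q)\in\mathrm{Ok}(u_1)\subseteq\mathrm{Ok}(u_1^-)=\mathrm{Ok}(u_3^-)\subseteq\mathrm{Ok}(P_2y_3).$$
By $(*)$, the alignments at the letters of the final $g$ in $uY$ already appear in $u$. Hence $q\in\mathrm{Ok}(uY)$, and therefore $\delta_Y(q)\in\mathrm{Ok}(u)$.

Similarly, at the pair $(\delta_gq,\delta_gr)$ we have
$$\mathrm{Diag}(P_2y_3)\subseteq\mathrm{Diag}(u_3)=\mathrm{Diag}(u_1),$$
so $\mathrm{Diag}(uY)(q,r)\subseteq\mathrm{Diag}(u)(q,r)$.

Apply these statements to the copies of $Y$ from right to left. As shown in (2), the alignments at each copy are among those in $uY$.

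(4) The image $V$ of $\delta_W$ has $\rho$ elements. The word $Wy_1gW$ is a factor of $P_2$, so it also has rank $\rho$. Since $\delta_{y_1}=\delta_{y_3}$, the map $\delta_Y$ sends $V$ onto $V$. It thus permutes $V$, and $\delta_N$ is the identity on $V$. The image of $\delta_{W[0,v]}$ contains $V$ and has the same size, so it equals $V$. ∎

We cannot insert $N$ after every occurrence of $u$, because Lemma 15(4) needs a long enough piece of $W$ to follow. We must therefore select some occurrences, and do so consistently for occurrences that are compared with each other.

Identify an occurrence $o$ of $u$ in the solution with the pair $(i,a)$ such that it ends at position $i$ of $x_a$. Its *prefix* is $x_a[0,i]$, and it is *initial* if $i=|u|$. Its *value* $v(o)$ is the length of the longest prefix of $W$ that follows it.

Order the occurrences lexicographically. A *predecessor* of $o$ is an earlier occurrence whose prefix is a suffix of the prefix of $o$. Of any two predecessors of $o$, one is a predecessor of the other. Two occurrences are *comparable* if they are equal or one is a predecessor of the other.

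**Lemma 16.** *Consider a twin ladder. Suppose that each occurrence of $u$, together with its predecessors, takes at most $\Delta$ distinct values. Then the span is less than $2^{\Delta+1}$.*

**Proof.** Suppose not. Split $W$ into $\Lambda=2^{\Delta+1}$ consecutive pieces of rank $\rho$. We construct a solution of smaller weight.

*Marking.* Let $\nu(o)$ be the number of complete pieces in $W[0,v(o)]$. Initial occurrences remain unmarked, and we treat the others in order. Given $o$, consider its non-initial predecessors. Let $l$ be the largest $\nu$ of an unmarked one, or $0$ if there is none. Let $h$ be the smallest $\nu$ of a marked one, or $\Lambda$ if there is none. Mark $o$ if $\nu(o)\ge(l+h)/2$.

Taking $o$ into account changes $h-l$ only if $l<\nu(o)<h$. In that case $o$ has a value not taken by those predecessors, and at least half of $h-l$ remains. Thus $h-l\ge2$ throughout, which gives:

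- (M1) If $o$ is marked, then $W[0,v(o)]$ has rank $\rho$. If $o$ is unmarked and non-initial, then $v(o)<|W|$.
- (M2) Let $o,o'$ be comparable and non-initial, with $o$ unmarked and $o'$ marked. Then $v(o)<v(o')$, and $W[v(o)+1,v(o')]$ has rank $\rho$.

*Insertion.* Insert $N$ after each marked occurrence. By (M1) and Lemma 15(4), applied from right to left, every old letter keeps its state. The start states are unchanged.

Call a node *short* if $u$ does not occur in it. The old and new words have the same short nodes. By Lemma 15(2), the short nodes ending just after an inserted $N$ are the same as those ending just before it. By induction, the short nodes ending just before any old letter are therefore the same in the old and new words.

Proper prefixes of $u$ are short. So the occurrences of $u$ end at the same old letters as before, and none ends inside an insertion.

*Signals.* Consider a new alignment whose matched part is short. Its first position is an old letter. If its second position is old too, it is an old alignment, and the shift is $0$ in both or in neither. Otherwise the matched part lies within an inserted $uN$. Then the shift is positive, and Lemma 15(3) shows that $\mathsf{bad}$ is not emitted.

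Now suppose that the matched part contains $u$. Follow both sides from left to right. The first occurrences of $u$ on the two sides are comparable in the old solution, by the statement on short nodes. As long as corresponding occurrences are both marked or both unmarked, the two sides receive the same insertions, and the next corresponding occurrences are again comparable.

During this stage, an alignment of two old letters is an old alignment. An alignment inside two insertions emits only signals already emitted along the two preceding copies of $u$, by Lemma 15(3). The shift is $0$ in the new words exactly when it was $0$ in the old ones.

It remains to consider the first pair of corresponding occurrences of which exactly one is marked. There are two cases.

- *The unmarked occurrence is initial.* The shift is positive, and a prefix of some word is being compared with $uN$. Since $u$ does not recur in $uN$, this prefix receives no insertion while the comparison lasts. It is thus an old node, and the comparison ends within $uWy_3$ by Lemma 15(2). By Lemma 15(3), $\mathsf{bad}$ is not emitted.

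- *Both occurrences are non-initial.* Let their values be $v<v'$, as in (M2). By Lemma 15(1), the unmarked side has no insertion in its next $|W|$ letters. As $N$ begins with $W$, the old and new comparisons both stop at the $(v+1)$-th letter, and involve the same letters.

  They also involve the same states. On the marked side, consider the old and new states after $i\le v+1$ letters. Both lie in the image of $\delta_{W[i,v']}$, and $\delta_{W[0,i]}$ sends both to the state after $u$. This map is injective on that image, because $W[i,v']$ and $W[0,v']$ both have rank $\rho$. So the two states are equal.

This analysis also shows that every old alignment of shift $0$ has a new counterpart with the same signals. The set of signals emitted at shift $0$ is therefore unchanged, and the new words form a solution.

*Weight.* Suppose $K_a<|u_1|$ and $x_a$ is nonempty. The prefix of $x_a$ of length $K_a+1$ is a short node followed by one letter. In the new words, it cannot occur at a positive offset ending at an old letter, since it would then do so in the old words. By Lemma 15(2), it cannot end inside an insertion either. So $K_a$ does not increase.

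Every $K_a\ge|u_1|$ exceeds $|u_3|$, by the definition of a twin ladder. This includes $K_b$, since $P_2$ recurs in $P_3$.

The new $x_b$ still begins with $uW$. A comparison of $x_b$ starting at an unmarked non-initial occurrence of $u$ fails within $uW$, by (M1) and Lemma 15(1). One starting at a marked occurrence fails within $uWy_3$, as seen above. So the new $K_b$ is less than $|u_3|$.

If $s$ of the old $K_a$ were less than $|u_1|$, then the first $s$ entries of the weight do not increase, and the next entry decreases. This contradicts minimality. ∎

The hypothesis of Lemma 16 has yet to be secured. We shall see that it can fail only if there is a long ladder further along the solution.

**Proof of Theorem 12.** We show by induction on $\rho$ that there is a bound $D_\rho$ on the length of every ladder whose $P_i$ all have rank at most $\rho$. We can take $D_0=0$. Given $D_{\rho-1}$, put
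$$\Delta=k+k\bigl(9+k(D_{\rho-1}+d_0)\bigr),\qquad\Lambda=2^{\Delta+1}.$$

*Claim: no twin ladder of rank $\rho$ has span at least $\Lambda$.*

Suppose otherwise, and choose one with $P_1$ as long as possible. We verify the hypothesis of Lemma 16, which is a contradiction.

Call a non-initial occurrence of $u$ *new* if its value differs from the values of all its predecessors. The initial occurrence in $x_b$ is one of these and has value $|W|$, so a new occurrence has value less than $|W|$.

Fix an occurrence. Among it and its predecessors, consider the new occurrences lying in one word $x_a$. Let $R_1,\dots,R_e$ be their prefixes, in increasing order. Each is a prefix and a suffix of the next. There are at most $k$ initial occurrences, so it suffices to show that
$$e\le9+k(D_{\rho-1}+d_0).$$

First, $|R_{i+2}|>|R_i|+|u|$. Otherwise the two successive gaps $h_1,h_2$ are periods of $u$, with $h_1+h_2\le|u|$. Both exceed $|W|$ by Lemma 15(1). For $1\le j\le|W|$, the $j$-th letters after $R_i$ and after $R_{i+1}$ are $u(|u|-h_1+j)$ and $u(|u|-h_2+j)$. Both equal $u(|u|-h_1-h_2+j)$. The two occurrences would then have the same value, although the second is new.

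Put $m'=|uW|$, so that $m'\le2|u|$. For $i\ge9$ we obtain
$$|R_i|>5|u|\ge2m'+|u|.$$

Let $9\le i<e$, let $v$ be the value at $R_i$, and let $t$ be the prefix of $x_a$ of length $|R_i|+v+1$. Then
$$|f(t)|\le|u|+v<m',$$
because a longer node would contain the last occurrence of $u$ in $R_i$ and would exhibit a predecessor with the same value.

On the other hand, $t$ is a prefix of $R_{i+1}$, and $|f(R_{i+1})|\ge|R_i|>m'$. So there is a shortest prefix $R_iz_i$ of $R_{i+1}$ that extends $t$ and satisfies $|f(R_iz_i)|=m'$.

There are at most $k$ nodes of length $m'$. Grouping by $f(R_iz_i)$ divides the pairs $(R_i,z_i)$, for $9\le i<e$, into at most $k$ ladders with threshold $m'$. Condition (L3) holds because $v+1\le m'$.

Each $R_i$ contains $W$, so it has rank at most $\rho$. In each of these ladders, at most $D_{\rho-1}$ of the $R_i$ have smaller rank. If $d_0$ of them had rank $\rho$, then (O1) would give a twin ladder of rank $\rho$. Its window would contain $u$, and hence $W$, so its span would be at least $\Lambda$. Its first word would be longer than $P_1$, contrary to our choice. This proves the bound on $e$, and the claim.

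*End of the induction.* Choose $j$ with $2^{j-1}-1\ge\Lambda$. Suppose a ladder had $j+d_0$ rungs with $P_i$ of rank $\rho$. By (O1) and (O3), the last $d_0$ of them would contain a twin ladder contradicting the claim. We may thus take
$$D_\rho=D_{\rho-1}+j+d_0.$$

*From ladders to depth.* Let $p$ be a node. For each $\sigma\in\mathrm{Next}(p)$, take the shortest suffix $p_\sigma$ of $p$ such that $p_\sigma\sigma$ is a node. Then $f(p_\sigma\sigma)$ is empty.

Fix $b$, and consider the letters $\sigma$ for which $p_\sigma\sigma$ is a prefix of $x_b$. Their words $p_\sigma$ are distinct. After discarding an empty one, the pairs $(p_\sigma,\sigma)$, ordered by length, form a ladder with threshold $0$. Hence
$$|\mathrm{Next}(p)|\le k\,(D_{|Q|}+1).\qquad∎$$

This completes the proof of Theorem 4.

## B Proof of Theorem 6

We reduce the halting problem for two-counter machines started with empty counters, which is undecidable [Min67]. Write $\langle p,q\rangle$ for $\mathrm{node}(p,q)$.

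*Numerals.* Put $0=\bot$ and $m+1=\langle m,\bot\rangle$. The formula
$$\mathrm{Num}(m):\quad m\le m+1\ \wedge\ m+1\not\le m$$
defines the finite numerals, on which $\le$ is the usual order.

*Lists.* The *list* with numerals $z_0,\dots,z_{l-1}$ as entries is the tree
$$\langle\langle\cdots\langle\bot,z_{l-1}\rangle\cdots,z_1\rangle,z_0\rangle.$$
Lists are ordered by length and entrywise. For a numeral $K$, the solutions of $e\le\langle e,K\rangle$ are the finite or infinite lists with non-increasing entries at most $K$. So, for a numeral $M$, the formula
$$\mathrm{List}(z,M):\quad\exists e,K.\ \ \mathrm{Num}(K)\ \wedge\ z\le e\le\langle e,K\rangle\ \wedge\ M+1\not\le z$$
says that $z$ is a list of length at most $M$. Adding $M\le z$ makes the length exactly $M$.

*Selecting a position.* Let $\mathrm{One}(z)$ state that there are $y,y',r,e$ with
$$\langle z,\bot\rangle\le y,\qquad\langle y,\bot\rangle\le y,\qquad z\le\langle y',\top\rangle,\qquad y'\le\langle y',\top\rangle,$$
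$$y\le r,\qquad y'\le r,\qquad e\le\langle e,1\rangle,\qquad e\not\le r.$$
For a list $z$, this holds exactly when $z$ has at most one nonzero entry.

To see this, say that a tree *covers* $i$ if it lies above the list $0,\dots,0,1$ of length $i+1$. If $z$ covers two positions $i<j$, then $y$ covers every position greater than $i$, and $y'$ covers every position less than $j$. So $r$ covers every position, and $e\le r$.

Conversely, suppose all entries other than $z_i$ are zero. Choose the witnesses as follows.

- $y$ has $i+1$ entries $0$, and its left branch then ends in $\top$.
- $y'$ is a list as long as $z$, with entries $z_i$ before position $i$ and $0$ from there on.
- $r$ has $i$ entries $z_i$ and one entry $0$, and its left branch then ends in $\top$.
- $e$ is the list of $i+1$ entries $1$.

*Reading an entry.* Let $\mathrm{At}(X,m,z)$ state that there are $z',z'',y,e$ with
$$z'\le z,\qquad z'\le X,\qquad\langle y,m\rangle\le y,\qquad z'\not\le y,$$
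$$z''\le z,\qquad z''\le e\le\langle e,m+2\rangle,\qquad z''\not\le X.$$
Suppose that $X$ is a list, $m$ is a numeral, and $z$ is a list no longer than $X$ whose only possibly nonzero entry is $z_i$.

The tree $y$ lies above every list with entries at most $m$, so the first line forces $X_i\ge m+1$. The second line forces $X_i<m+2$. Thus $\mathrm{At}(X,m,z)$ implies $X_i=m+1$.

The converse holds when $z_i\ge m+2$. Take $z'$ and $z''$ with single nonzero entries $m+1$ and $m+2$ at position $i$, and take $e$ constant. Take $y$ with $i+1$ entries $m$, followed by $\top$.

*The reduction.* A configuration of the machine is a triple of numbers: the control state and the two counters. We start in $(0,0,0)$, and the halting state is $h\ne0$. The transition relation is expressed by a quantifier-free formula $\mathrm{Step}(\vec m,\vec n)$ on numerals.

Consider the sentence stating that there are a numeral $M$ and lists $Y^1,Y^2,Y^3$ of length $M$ such that, with $X^j=\langle Y^j,1\rangle$:

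1. some $z$ satisfies $\mathrm{List}(z,M)\wedge\mathrm{One}(z)\wedge\mathrm{At}(Y^1,h,z)$;
2. for all $z$ and all numerals $\vec m,\vec n$,
$$\mathrm{List}(z,M)\wedge\mathrm{One}(z)\wedge\bigwedge_{j=1}^3\bigl(\mathrm{At}(X^j,m_j,z)\wedge\mathrm{At}(Y^j,n_j,z)\bigr)\ \Rightarrow\ \mathrm{Step}(\vec m,\vec n).$$

We also require that all entries of the $Y^j$ be positive. This is the universal condition
$$\forall e.\ \ e\le\langle e,1\rangle\wedge M+1\not\le e\ \Rightarrow\ e\le Y^j.$$

The formulas $\mathrm{List}$, $\mathrm{One}$ and $\mathrm{At}$ are existential, so the whole sentence has a prenex form $\exists^*\forall^*$. Since $Y^j_i=X^j_{i+1}$, it says that the entries of $X^1,X^2,X^3$, each decreased by one, form a run that starts in $(0,0,0)$ and reaches the state $h$. In each of the three domains, it is true exactly when the machine halts. ∎
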